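\documentclass{llncs}
\usepackage{amssymb,amsmath}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{A Kakeya Approach to the Erd\H{o}s Discrepancy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Erd\H{o}s asked whether every infinite $\pm1$ sequence has unbounded sums along
homogeneous arithmetic progressions. Konev and Lisitsa showed that a sum of
modulus $3$ appears within $1161$ terms, and Tao proved that the sums are
unbounded. We show that every $\pm1$ sequence of length $N$ has discrepancy at
least $(\log\log N)^{1-o(1)}$. Earlier bounds went no further than a small power
of $\log\log N$, even for completely multiplicative sequences. More precisely, a
sum of modulus $(\log L)^{1-o(1)}$ appears on at most $L$ consecutive terms of a
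homogeneous progression once $N\ge\exp(L^{O(\log\log L)})$. For unit vectors in a
Hilbert space we obtain a sum of norm $c\sqrt{\log L}$. In terms of $L$, the
first bound has the optimal exponent and the second has the optimal order. The
proofs use no correlation estimates for multiplicative functions.
\end{abstract}

\section{Introduction}
Combinatorial discrepancy theory asks how evenly a two-colouring of a set can
split all members of a given family of subsets. For arithmetic progressions in
$\{1,\dots,N\}$, Roth~\cite{Roth} showed by Fourier analysis that an imbalance of
order $N^{1/4}$ is unavoidable. The \emph{homogeneous} progressions
$d,2d,\dots,kd$ are much easier to balance, and lower bounds for them are much
harder to prove.

Let $x_1,\dots,x_N$ be signs or, more generally, unit vectors in a Hilbert space
with norm $|\cdot|$. The \emph{discrepancy} of the sequence is
$\max_{kd\le N}|\sum_{j=1}^k x_{jd}|$. A \emph{homogeneous segment} is a set
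$\{(a+1)d,\dots,(a+h)d\}$ with integers $a\ge0$ and $d,h\ge1$. The
\emph{$L$-discrepancy} is the largest norm of a sum over a homogeneous segment
in $[1,N]$ with at most $L$ terms. It is at most twice the discrepancy.

Erd\H{o}s~\cite{Erdos} conjectured that the discrepancy of $\pm1$ sequences tends
to infinity with $N$, and later that it grows at least like $\log N$
(see~\cite{EG}). An example of Borwein, Choi and Coons~\cite{BCC} attains this
rate. Using SAT solvers, Konev and Lisitsa~\cite{KL} proved that the longest
sequence of discrepancy $2$ has $1160$ terms.

Tao~\cite{Tao} then proved that the discrepancy is unbounded, also for unit
vectors. He combined a reduction to multiplicative functions, found by the
Polymath5 project, with his logarithmically averaged Elliott theorem. The
strongest explicit rates we know of are due to McNamara~\cite[Theorem
4.1.1]{McN}, whose exponent is $1/484-o(1)$, and to Helfgott and
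Radziwi\l\l~\cite[Section 9.4]{HR}. Even for completely multiplicative sequences
they give only a small power of $\log\log N$; see the account
in~\cite[Section 1.1]{KMT}.

In this paper we prove that all $\pm1$ sequences have discrepancy at least
$(\log\log N)^{1-o(1)}$. In other words, no sequence of length
$\exp\exp(C^{1+o(1)})$ has discrepancy at most $C$. For unit vectors we obtain
the bound $c\,(\log\log N/\log\log\log N)^{1/2}$. Both results come from bounds
on the $L$-discrepancy that essentially match the known examples. We do not
settle the conjectured rate $\log N$.

\section{Kakeya Encoding}\label{sec:enc}
Roth's method needs all translates of a progression, whereas our hypothesis
concerns one residue class for each difference. In this section we encode a
translation-invariant family of lines in $\Z^2$ by homogeneous segments. We take
many heavily overlapping copies of a grid and choose one random line in each.
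There are so many more lines than points that this sample represents the whole
family. The Chinese remainder theorem then makes all the chosen lines
homogeneous at once. The overlapping comes from an arithmetic Kakeya set of Green
and Ruzsa~\cite[Section 5]{GR}, who also use the Chinese remainder theorem to
make progressions homogeneous~\cite[Section 4]{GR}.

We write $e(\theta)=e^{2\pi i\theta}$, $\|\theta\|$ for the distance from
$\theta$ to $\Z$, and $\E$ for an average. The norms $\|\cdot\|_r$ are taken with
respect to uniform probability measure. Denominators always refer to fractions
in lowest terms. Implied constants are absolute unless indicated.

A \emph{test} is a finite set $V\subset\mathbb N^2$ with a probability
distribution on finitely many \emph{lines}. A line $\sigma$ is a possibly empty
set $\{z+jw:1\le j\le h\}\subseteq V$, together with its direction
$w\in\mathbb N^2$. The test has \emph{size} $R$ if $|V|\le R$ and all points and
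directions lie in $[1,2^R]\times[1,R]$. Given $R$, let $D$ be the product of the
first $r=\lceil20\log R\rceil$ odd primes. Then
\[
(2/3)^r\le R^{-8},\qquad D\ge R^{20},\qquad \log D\ll\log R\,\log\log R .
\]
The \emph{$D$-smooth part} of an integer is its largest divisor with no prime
factor above $D$. A form $\lambda(u,v)=Au+Bv$ with integers $1\le A,B\le4^D$ is
\emph{admissible} if, for every line $\sigma$ with direction $w$, the $D$-smooth
part of $\lambda(w)$ divides $\lambda(z)$ for all $z\in\sigma$.

\begin{proposition}\label{prop:enc}
Consider a test of sufficiently large size $R$ whose lines have at most $L$
points, and an admissible form $Au+Bv$. Let $N\ge\exp(D^6)$, and let
$x_1,\dots,x_N$ be unit vectors of $L$-discrepancy at most $C$. Then there are
integers $n,B'$ such that $G(u,v)=x_{n+Au+B'v}$ is defined on $V$ and
\[
\E_\sigma\Big|\sum_{z\in\sigma}G(z)\Big|^2\le C^2+2 .
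\]
\end{proposition}
\begin{proof}
\emph{Copies.} For $1\le\delta\le D$ let $b_\delta\in[0,D)$ be the residue of
$\delta^2$ modulo $D$, and put
\[
\Phi_\delta(u,v)=(u,v,b_\delta+v\delta),\qquad
\mathcal P=\bigcup_\delta\Phi_\delta(V).
\]
For fixed $v$, the polynomial $\delta^2+v\delta$ takes $(p+1)/2\le2p/3$ values
modulo an odd prime $p$. So the third coordinate, which lies in $[0,(R+1)D)$,
occupies at most $(2/3)^rD$ classes modulo $D$. Hence $|\mathcal P|\le2D/R^6$.

\emph{Sampling.} Draw lines $\sigma_1,\dots,\sigma_D$ independently from the
test. For fixed $a,a'\in\{\pm1\}^{\mathcal P}$, the variables
\[
\Big(\sum_{z\in\sigma_\delta}a(\Phi_\delta z)\Big)
\Big(\sum_{z\in\sigma_\delta}a'(\Phi_\delta z)\Big)\qquad(1\le\delta\le D)
\]
are independent and bounded by $R^2$. By Hoeffding's inequality, their average
differs from its expectation by more than $1$ with probability at most
$2\exp(-D/2R^4)$. This is less than $4^{-|\mathcal P|}$, so we can fix the
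$\sigma_\delta$ such that the difference is at most $1$ for all $a,a'$. The
difference is a real bilinear form in $a,a'$. By Grothendieck's inequality, it is
at most $2$ when products of signs are replaced by real inner products of unit
vectors. Thus every unit-vector-valued $f$ on $\mathcal P$ satisfies
\begin{equation}\label{eq:sample}
\E_\delta\E_\sigma\Big|\sum_{z\in\sigma}f(\Phi_\delta z)\Big|^2
\le\E_\delta\Big|\sum_{z\in\sigma_\delta}f(\Phi_\delta z)\Big|^2+2 .
\end{equation}

\emph{Embedding.} Let $w_\delta=(s_\delta,t_\delta)$ be the direction of
$\sigma_\delta$, and $k_\delta$ the $D$-smooth part of $\lambda(w_\delta)$. Note
that $\lambda(w_\delta)\le8^D$. Put $Q=D!\prod_\delta k_\delta$ and
$\Gamma=9^DQ$. For nonnegative multiples $\Omega,n_0$ of $Q$, to be chosen, let
\[
\psi(u,v,y)=n_0+\lambda(u,v)+\Omega v+\Gamma y .
\]
Then $\psi\Phi_\delta$ maps $\sigma_\delta$ to a progression with difference
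\[
d_\delta=\lambda(w_\delta)+t_\delta(\Omega+\Gamma\delta)=k_\delta m_\delta .
\]
Since $m_\delta\equiv\lambda(w_\delta)/k_\delta\pmod{D!}$, all prime factors of
$m_\delta$ exceed $D$. For $\delta\ne\delta'$, the integer
\[
t_{\delta'}d_\delta-t_\delta d_{\delta'}
=t_{\delta'}\lambda(w_\delta)-t_\delta\lambda(w_{\delta'})
+t_\delta t_{\delta'}\Gamma(\delta-\delta')
\]
is nonzero, does not depend on $\Omega$, and has size $\exp(O(D^2))$. Let $p>D$
be a prime dividing one of these integers. Each condition $p\nmid d_\delta$
excludes one class of $\Omega$ modulo $p$, so some class satisfies all $D$
conditions. Choose $\Omega\le\exp(O(D^4))$ in such a class for every such $p$.
The $m_\delta$ are now pairwise coprime, and coprime to $Q$.

Next choose $n_0<Q\prod m_\delta\le\exp(O(D^5))$ so that $m_\delta$ divides the
first term of $\psi\Phi_\delta(\sigma_\delta)$ whenever $\sigma_\delta$ is
nonempty. By admissibility $k_\delta$ divides that term too, so the progression
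is a homogeneous segment. Also $\psi(\mathcal P)\subseteq[1,N]$. For
$f(z)=x_{\psi(z)}$ the right side of (\ref{eq:sample}) is therefore at most
$C^2+2$. Some $\delta$ on the left gives the claim, with
$n=n_0+\Gamma b_\delta$ and $B'=B+\Omega+\Gamma\delta$.\qed
\end{proof}

Both tests used below have size $L^{O(1)}$. So there is an absolute constant
$c_0$ such that Proposition~\ref{prop:enc} applies to them whenever
\[
N\ge N_0(L):=\exp\big(L^{c_0\log\log L}\big).
\]
They are built from boxes $[1,U]\times[1,I]$. Suppose that $hs\le U$ and
$ht\le I$. A \emph{random $(s,t,h)$-line} is the intersection of the box with
$\{z+j(s,t):1\le j\le h\}$, where $z$ is a uniform integer point of
$(-U,U]\times(-I,I]$. A unit-vector-valued $G$ on the box has the
\emph{spectral measure}
\[
d\nu=\frac{|\hat G(\alpha,\beta)|^2}{UI}\,d\alpha\,d\beta,\qquad
\hat G(\alpha,\beta)=\sum_{u,v}G(u,v)e(-\alpha u-\beta v),
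\]
which is a probability measure on $(\mathbb R/\Z)^2$. (A real Hilbert space is
first complexified.) With $K_h(\theta)=\sum_{j=1}^he(j\theta)$, Parseval's
identity gives
\begin{equation}\label{eq:parseval}
\E_\sigma\Big|\sum_{z\in\sigma}G(z)\Big|^2
=\frac14\int|K_h(s\alpha+t\beta)|^2\,d\nu .
\end{equation}
We shall also use, for integers $X\ge2$, the bound
\begin{equation}\label{eq:kernel}
\E_{1\le h\le X}|K_h(\theta)|^2\gg\min(X,\|\theta\|^{-1})^2 .
\end{equation}
Indeed, $|K_h(\theta)|=|\sin\pi h\theta/\sin\pi\theta|$. If $\|\theta\|\ge1/X$,
the mean of $\sin^2\pi h\theta$ is at least $1/4$. Otherwise $|K_h(\theta)|\gg h$
for $h\le X/2$.

\section{Results}
We first recall the examples against which our bounds should be measured. Let
$\chi$ be the nonprincipal character modulo $3$. For $3\nmid b$, put
$x_{3^ab}=\chi(b)$ as in~\cite{BCC}, or $x_{3^ab}=\chi(b)\mathbf e_a$ with
orthonormal $\mathbf e_a$ as in~\cite{Tao}. It suffices to consider segments
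with $d=1$. In an interval of at most $L$ integers, each $a$ with $3^a<L$
contributes a sum of norm at most $1$, and at most one term is left over. This
gives the following known fact.
\begin{proposition}\label{prop:examples}
There is an infinite $\pm1$ sequence whose $L$-discrepancy is at most
$\log_3L+2$ for all $L$, and an infinite sequence of unit vectors whose
$L$-discrepancy is at most $\sqrt{\log_3L+2}$ for all $L$.
\end{proposition}

\subsection{Sequences of Signs}
We first replace the sequence by a periodic $\pm1$ function. We then use
integrality to find many large, independent Fourier coefficients of its partial
sums.

For a periodic function $g=\sum_{\gamma\in\mathbb Q/\Z}\hat g(\gamma)e(\gamma\,\cdot)$
on $\Z$, let $g_q$ be the part of the sum in which $\gamma$ has denominator $q$.
Then $g^{(m)}=\sum_{q\mid m}g_q$ is the average of $g$ over classes modulo $m$.
We use the large sieve inequality~\cite[Chapter 7]{IK} and its dual: if the
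points $\gamma$ are $Y^{-2}$-separated modulo $1$ and $n$ runs over $T$
consecutive integers, then
$\sum_\gamma|\E_ny_ne(-\gamma n)|^2\le(1+Y^2/T)\,\E_n|y_n|^2$.

\begin{proposition}\label{prop:model}
There is an absolute $c>0$ with the following property. Let $L$ be large,
$H=L^c$ and $1\le C\le\log L$. Suppose that some $\pm1$ sequence of length
$N\ge N_0(L)$ has $L$-discrepancy at most $C$. Then there is a periodic
$g:\Z\to\{\pm1\}$ such that
\begin{enumerate}
\item[(a)] $\sum_q\min(q,H^3)\|g_q\|_2^2\ll C^2$;
\item[(b)] $|\sum_{j=1}^hg^{(m)}(js)|\le2C$ whenever $h\le m\le H$ and
$\gcd(s,m)=1$;
\item[(c)] $|g^{(m)}(0)|\le1/2$ whenever $m\le H$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Weyl's inequality in the form of~\cite[Lemma 4.4]{GT}, there is an absolute
integer $\kappa$ such that, for $1\le j<h$ and all $T$,
\begin{equation}\label{eq:weyl}
|\E_{a\le T}\,e(4ja^2\alpha)|>\frac1{4h}\quad\Longrightarrow\quad
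\|q\alpha\|\le\frac{h^\kappa}{T^2}\ \text{ for some }1\le q\le h^\kappa .
\end{equation}
Put $Y=L^\kappa$, $L_1=\lfloor L^{1/(100\kappa)}\rfloor$ and
$Y_1=L_1^\kappa\le L^{1/100}$. Let $S$ be a sufficiently large fixed power of
$Y$, and let $\mathcal S$ be the set of integers in $(S,2S]$ with no prime factor
up to $Y$. By the fundamental lemma of the sieve~\cite[Chapter 6]{IK}, every
reduced class to a modulus $q\le Y$ contains $\asymp S/(\varphi(q)\log Y)$
elements of $\mathcal S$. Put $T=S^{10}$.

\emph{Step 1: an almost periodic interval.} In the box $[1,4T^2L]\times[1,L]$,
take as a test the random $(4a^2,1,h)$-line, with $a\in[1,T]$ and
$h\in\{L_1,L\}$ uniform. Choose an odd $B\le4^D$ such that $-B$ is a quadratic
nonresidue modulo every odd prime up to $D$. Then $4a^2+B$ has no prime factor
up to $D$, so $u+Bv$ is admissible. Proposition~\ref{prop:enc} provides
$G(u,v)=x_{n+u+B'v}$. Let $\nu$ be its spectral measure.

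For $h\in\{L_1,L\}$, let $\mathfrak N_h$ be the set of $\alpha$ within $Y/T^2$ of
a fraction with denominator at most $h^\kappa$. Expanding the square and using
(\ref{eq:weyl}), we get $\E_a|K_h(4a^2\alpha+\beta)|^2\ge h/2$ for
$\alpha\notin\mathfrak N_h$. So (\ref{eq:parseval}) gives
$\nu(\alpha\notin\mathfrak N_h)\ll C^2/h$.

Extend $G$ by zero. For a window of $T$ consecutive points in a row, let
$c_\gamma$ be the mean of $G(u,v)e(-\gamma u)$ on the window. Let $\Sigma_h$ be
the sum of $|c_\gamma|^2$ over $\gamma$ of denominator at most $h^\kappa$. By
Parseval, the sum of $|c_\gamma|^2$ over all windows, divided by the size of the
box, equals $\int|K_T(\alpha-\gamma)/T|^2d\nu$. The integrand is $1-O(Y^2/T^2)$
when $\|\alpha-\gamma\|\le Y/T^2$. The large sieve gives $\Sigma_h\le1+Y^2/T$,
and only a proportion $O(1/T)$ of the windows meeting the box cross its boundary.
Hence the mean of $\Sigma_h$ over windows inside the box is at least
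$1-O(C^2/h)$. By Markov's inequality, one such window has
$\Sigma_h\ge1-O(C^2/h)$ for both values of $h$.

This window corresponds to an interval $J\subseteq[1,N]$ of $T$ integers.
Changing only phases, we now set $c_\gamma=\E_{n\in J}x_ne(-\gamma n)$. Let $F$
and $f$ be the sums of $c_\gamma e(\gamma n)$ over denominators at most $Y$ and
at most $Y_1$, respectively. Both are real. Expanding the squares and using the
dual large sieve, we obtain
\begin{equation}\label{eq:approx}
\E_J|x-F|^2\ll C^2/L,\qquad \E_J|x-f|^2\ll C^2/L_1 .
\end{equation}

\emph{Step 2: dilations.} Put $J_s=J\cap s\Z$, and let $r(n)$ count the divisors
of $n$ in $\mathcal S$. Then
$\E_Jr^2\le\sum_{s,s'\in\mathcal S}(\gcd(s,s')/S^2+1/T)\ll\log L$. By
Cauchy--Schwarz,
\[
\E_{s\in\mathcal S}\E_{J_s}|x-F|\ll(\log L)\,\E_J\,r|x-F|
\ll(\log L)^{5/2}L^{-1/2}.
\]
Call $s\in\mathcal S$ \emph{good} if $\E_{J_s}|x-F|\le L^{-1/4}$. All but a
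proportion $O(L^{-1/5})$ are good. So the good $s$ in any reduced class modulo
$q\le Y_1$ form a proportion $\gg1/q$ of $\mathcal S$.

Let $s$ be good and $h\le Y_1$. For $n\in J_s$ put $y_n=\sum_{j=1}^hx_{n+js}$ if
$n+hs\in J$, and $y_n=0$ otherwise. Then $|y_n|\le C$. As $\gamma$ runs over
fractions of denominator at most $Y$, the points $s\gamma$ are
$Y^{-2}$-separated. Replacing $x$ by $F$ and summing geometric series therefore
gives
\begin{equation}\label{eq:coef}
\E_{n\in J_s}\,y_ne(-\gamma n)=c_\gamma K_h(s\gamma)+O(hL^{-1/4}).
\end{equation}
By the large sieve, $\sum|c_\gamma K_h(s\gamma)|^2\ll C^2$, where the sum is over
denominators at most $Y_1$. Average this over $h\le Y_1$ and good $s$. For
$\gamma=b/q$, keep only those $s$ with $sb\equiv1\pmod q$ and apply
(\ref{eq:kernel}). The result is
\begin{equation}\label{eq:energy}
\sum_{q\le Y_1}q\|f_q\|_2^2\ll C^2 .
\end{equation}
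Now let $h\le m\le Y_1$, and sum (\ref{eq:coef}) over the $\gamma$ with
$m\gamma=0$. The left side becomes $m\,\E_{J_s}y_n1_{m\mid n}$. Since good $s$
occur in every reduced class, we get
\begin{equation}\label{eq:sums}
\Big|\sum_{j=1}^hf^{(m)}(js)\Big|\le\tfrac32C\qquad\text{if }\gcd(s,m)=1 .
\end{equation}
Cutting $J\cap m\Z$ into segments of at most $L$ terms also gives
\begin{equation}\label{eq:zero}
f^{(m)}(0)=m\,\E_{n\in J}\,x_n1_{m\mid n}=O(C/L).
\end{equation}

\emph{Step 3: rounding.} The period of $f$ may be far longer than $J$, so we
compare the two by moments. Let $q_1,\dots,q_6\le Y_1$ have least common multiple
$n$. Suppose that a prime power $p^k\,\|\,n$ divides only one $q_i$. Averaging
over shifts by multiples of $n/p$ then shows that $\E\prod f_{q_i}=0$.
Otherwise, describe a class modulo $n$ by the base $p$ digits of its components.
Each digit is an argument of at least two of the $f_{q_i}$. Applying
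Cauchy--Schwarz to one digit at a time, as in the fundamental lemma
of~\cite{MV}, gives
\[
\Big|\E\prod_if_{q_i}\Big|\le\frac1n\prod_i\big(q_i\|f_{q_i}\|_2^2\big)^{1/2}
\ll\frac{C^6}n .
\]
Hence $\|f\|_6^6\ll C^6\sum_{n\le Y_1^6}\tau(n)^6/n\ll(\log L)^{70}$, where
$\tau$ counts divisors.

For a fixed polynomial in $f$ of degree at most $6$, the means over $J$ and over
a period differ by $O(Y_1^{18}/T)$. So (\ref{eq:approx}) yields
\[
\E_J|f-x|^4\le(\E_J|f-x|^2)^{1/2}(\E_J|f-x|^6)^{1/2}\ll L_1^{-1/3}.
\]
As $f^2-1=(f-x)(f+x)$, the mean of $(f^2-1)^2$ is $O(L_1^{-1/3})$ over $J$, and
hence over a period. Let $g$ be the sign of $f$, with $g=1$ where $f=0$. Then
$|g-f|\le|f^2-1|$, so $\|g-f\|_2\le H^{-3}$ for $c=1/(2000\kappa)$. In
particular, $|g^{(m)}-f^{(m)}|\le H^{-5/2}$ for $m\le H$. Now (a), (b) and (c)
follow from (\ref{eq:energy}), (\ref{eq:sums}) and (\ref{eq:zero}).\qed
\end{proof}

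The next proof uses two classical tools, which are stated and proved in
Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:periodic}
Let $0<\eps<1$, let $H$ be large in terms of $\eps$, and let $C\ge1$. If a
periodic $g:\Z\to\{\pm1\}$ satisfies (a)--(c), then $C\ge(\log H)^{1-5\eps}$.
\end{proposition}
\begin{proof}
Put $\ell=\log H$ and $\eta=1/\log\ell$. We may assume that $C\le\ell$. Write
$X\lesssim X'$ for $X\le(\log\ell)^{O_\eps(1)}X'$. An integer $n\le H^3$ has at
most $5\ell$ prime factors, so Mertens' theorem gives
\begin{equation}\label{eq:div}
\max\Big(\frac n{\varphi(n)},\ \sum_{y\mid n}y^{\eta-1}\Big)
\le\prod_{p\le\ell^2}(1-p^{\eta-1})^{-1}\lesssim1 .
\end{equation}
Put $E(q)=q\|g_q\|_2^2$ for $q\le H^3$, and $E(q)=0$ otherwise. By (a),
$\sum_qE(q)\ll\ell^2$. For $q\le H$ define $A_q(b)=q\,\hat g(b/q)$ on the units
$b$ modulo $q$. Then $\|A_q\|_2^2=qE(q)/\varphi(q)$.

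\emph{Step 1: $A_q$ is an average of cyclotomic integers.} Fix $q\le H$ and a
period $\prod p^{n_p}$ of $g$ that is divisible by $q=\prod p^{k_p}$. For each
$p$, form $\Theta_p\subseteq\Z/p^{n_p}\Z$ by choosing one uniform random point in
each class modulo $p^{k_p}$, all choices being independent. Put
$\Theta=\prod\Theta_p$ and
\[
Z_q(b)=\sum_{n\in\Theta}g(n)e(-bn/q).
\]
These numbers are the conjugates of an element of $\Z[e(1/q)]$, and
$\E Z_q=A_q$.

Write $Z_q(b)=\sum_\gamma\hat g(\gamma)U(\gamma-b/q)$, where
$U(\xi)=\sum_{n\in\Theta}e(\xi n)$. The law of $\Theta$ is translation
invariant, so the variables $U(\xi)$ are orthogonal. Moreover, $\E|U(\xi)|^2$ is
a product of factors that depend on the $p$-components $\xi_p$. The factor is
$p^{2k_p}$ if $\xi_p=0$, it is $0$ if $\xi_p\ne0=p^{k_p}\xi_p$, and it is
$p^{k_p}$ otherwise. Take $\xi=\gamma-b/q$ and average over $b$. The factor
vanishes unless $p^{k_p}$ divides the denominator of $\gamma$, and its average is
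at most $p^{2k_p}/\varphi(p^{k_p})$. Together with (a), this gives
\begin{equation}\label{eq:M}
M_q:=\E\|Z_q\|_2^2\le\frac{q^2}{\varphi(q)}\sum_{y\ge1}\|g_{qy}\|_2^2
\lesssim\sum_{y\ge1}\frac{E(qy)}y+\frac{\ell^2}{H^2}.
\end{equation}
The product of the conjugates of a nonzero algebraic integer has modulus at
least $1$. So $\|Z_q\|_2$ is either $0$ or at least $1$, and
$\|A_q\|_2\le\E\|Z_q\|_2\le M_q$. Summing (\ref{eq:M}) with the help of
(\ref{eq:div}), we obtain
\begin{equation}\label{eq:W}
\sqrt{E(q)}\le\|A_q\|_2\le M_q,\qquad\sum_{q\le H}M_q\le\ell^3 .
\end{equation}

\emph{Step 2: a new large coefficient.} Fix $m\le\sqrt H$ and write
$q^*=q/\gcd(q,m)$. We claim that some $q\le H$ satisfies
\begin{equation}\label{eq:new}
q\nmid m,\qquad q^*\le\exp(5\log^2\ell),\qquad\|A_q\|_1\gtrsim\ell^{-4\eps}.
\end{equation}
By (c), the function $\sum_{q\nmid m}g_q=g-g^{(m)}$ has modulus at least $1/2$ on
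$m\Z$. By (a), the sum of its terms with $q>H$ has mean square
$O(m\ell^2/H)=o(1)$ there. A term with $q\le H$ has mean square at most
$\gcd(q,m)\|g_q\|_2^2=E(q)/q^*$ there. The triangle inequality and (\ref{eq:W})
now give
\[
\frac13\le\sum_{q\le H,\ q\nmid m}\frac{M_q}{\sqrt{q^*}} .
\]
Insert (\ref{eq:M}) and put $n=qy$. Since $n^*\le yq^*$, we have
$y^{-1}(q^*)^{-1/2}\le y^{\eta-1}(n^*)^{-\eta}$. So (\ref{eq:div}) yields
$1\lesssim\sum_{n\nmid m}E(n)(n^*)^{-\eta}$. The terms with $n>H$ have
$n^*>\sqrt H$ and are negligible. Also $\sum_{n\le H}\sqrt{E(n)}\le\ell^3$ by
(\ref{eq:W}). Therefore
\[
\max_{q\nmid m}E(q)(q^*)^{-2\eta}\ge\ell^{-7}.
\]
Let $q$ attain this maximum. Then $E(q)\ge\ell^{-7}$ and
$(q^*)^{2\eta}\le\ell^{10}$. This is the required bound on $q^*$, and it implies
$q\le mq^*\le H$.

By maximality, $E(qy)\le y^{2\eta}E(q)$ for all $y$. Use this in (\ref{eq:M}) for
$y\le\ell^{10}$, and note that the larger $y$ contribute $O(\ell^{-8})$. We get
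$M_q\lesssim E(q)\le\|A_q\|_2^2$. If $\|Z_q\|_2\le\ell^2$, then
Lemma~\ref{lem:cyc} gives $\|Z_q\|_\infty\lesssim\ell^{4\eps}\|Z_q\|_2^2$.
Otherwise $\|Z_q\|_2\le\ell^{-2}\|Z_q\|_2^2$. Thus
\[
\|A_q\|_2^2=\E\langle Z_q,A_q\rangle
\lesssim M_q\big(\ell^{4\eps}\|A_q\|_1+\ell^{-2}\|A_q\|_2\big).
\]
Since $M_q\lesssim\|A_q\|_2^2$ and $0<\|A_q\|_2\lesssim\ell$, the claim
(\ref{eq:new}) follows.

\emph{Step 3: adding the coefficients.} Start with $m_0=2$. Let $q_j$ be given by
(\ref{eq:new}) for $m=m_{j-1}$, and put $m_j=2\lcm(m_{j-1},q_j)$. We can make
$t\gg\ell/\log^2\ell$ steps while keeping $m_t\le\sqrt H$. The sums
$\sum\epsilon_j/q_j$ with $\epsilon_j\in\{0,\pm1\}$ are distinct modulo $1$.
Indeed, if two coincide and $j$ is the last index at which they differ, then
$q_j$ divides $2\lcm(q_1,\dots,q_{j-1})$, which divides $m_{j-1}$.

Put $m=m_t$. For a unit $s$ modulo $m$, define
\[
P_s(h)=\sum_{j=1}^h\big(g^{(m)}(js)-\hat g(0)\big).
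\]
This is a real function on $\Z/m\Z$, and $|P_s|\le4C$ by (b). Taking differences
in $h$, we find that for $1<q\mid m$ and $\gcd(b,q)=1$,
\[
\E_s|\hat P_s(b/q)|=\frac{\|A_q\|_1}{q\,|1-e(b/q)|}
\asymp\frac{\|A_q\|_1}{q\,\|b/q\|}.
\]
By (\ref{eq:W}), the sum $W_s=\sum_\gamma|\hat P_s(\gamma)|$ therefore has mean
$O(\ell^4)$. Lemma~\ref{lem:riesz} and Jensen's inequality give
\[
t\,\ell^{-4\eps}\lesssim\E_s\sum_{j=1}^t|\hat P_s(1/q_j)|
\ll C\,\E_s\log(2+W_s)\ll C\log\ell .
\]
Hence $C\ge\ell^{1-5\eps}$ for large $H$.\qed
\end{proof}

Propositions~\ref{prop:model} and~\ref{prop:periodic} together give our main
result. By Proposition~\ref{prop:examples}, the exponent $1$ in it cannot be
increased.
\begin{theorem}\label{thm:signs}
Let $\eps>0$ and let $L$ be large in terms of $\eps$. Every $\pm1$ sequence of
length at least $\exp(L^{c_0\log\log L})$ has $L$-discrepancy at least
$(\log L)^{1-\eps}$.
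\end{theorem}
The largest $L$ with $N_0(L)\le N$ satisfies
$\log L\gg\log\log N/\log\log\log N$. Since a homogeneous segment is a difference
of two homogeneous progressions, we arrive at the following.
\begin{corollary}\label{cor:signs}
Every $\pm1$ sequence of length $N$ has discrepancy at least
$(\log\log N)^{1-o(1)}$. Equivalently, a $\pm1$ sequence of discrepancy at most
$C$ has length at most $\exp\exp(C^{1+o(1)})$ as $C\to\infty$.
\end{corollary}

\subsection{Sequences of Unit Vectors}\label{sec:vec}
Integrality is not available for vectors. In its place we average over
dilations, as in the Polymath5 reduction, and collect a contribution from each
power of a prime, as in~\cite[Section 4]{Tao}. The argument depends only on
Section~\ref{sec:enc}.

\begin{theorem}\label{thm:vec}
There is an absolute $c>0$ such that, for all large $L$, every sequence of at
least $\exp(L^{c_0\log\log L})$ unit vectors in a Hilbert space has
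$L$-discrepancy at least $c\sqrt{\log L}$.
\end{theorem}
\begin{proof}
We may assume that $L=4^\ell$ for an integer $\ell$. Let $C\ge1$ be the
$L$-discrepancy. Put $\Pi=\prod_{p\le\ell}p$ and $M=\lcm(1,\dots,\ell)^2\le L^2$.

\emph{Step 1: the directions.} Choose $h\in[1,L]$ uniformly. With probability
$1/2$ take $s=1$ and $t\in[1,\ell]$ uniform. Otherwise take $t=1$ and $s$ uniform
among the integers in $[1,L^{10}]$ coprime to $\Pi$. Put
$W(\alpha,\beta)=\E|K_h(s\alpha+t\beta)|^2$.

For $q>1$, let $p(q)$ be the largest prime factor of $q$, and $w(q)$ the largest
power of $p(q)$ dividing $q$. Let
\[
\mathcal Q=\{q\,p(q)^a:\ 1<q\mid M,\ 0\le a<\ell/p(q)\}.
\]
Since $p^{\ell/p}\le2^\ell$, each $q\in\mathcal Q$ has $\lcm(q,\Pi)\le L^3$ and
$w(q)\le\ell^22^\ell\le L$. Let $\mathfrak M_q$ be the set of $\alpha$ within
$L^{-7}$ of a fraction with denominator $q$. These sets are disjoint for
$q\in\mathcal Q\cup\{1\}$. We claim that, for all $\beta$,
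\begin{align}
W(\alpha,\beta)&\gg w(q)&&\text{if }\alpha\in\mathfrak M_q,\ q\in\mathcal Q,
\label{eq:major}\\
W(\alpha,\beta)&\gg\ell&&\text{if }\alpha\notin
\textstyle\bigcup_{1<q\mid M}\mathfrak M_q .\label{eq:minor}
\end{align}

For (\ref{eq:major}), let $b/q$ be the fraction near $\alpha$. Take $t=1$ and
split the range of $s$ into blocks of length $\lcm(q,\Pi)$. On a complete block,
$s(\alpha-b/q)$ varies by at most $L^{-4}$. Fix $s$ modulo the part of
$\lcm(q,\Pi)$ coprime to $p(q)$. Then $sb/q$ is uniform on a translate of the set
of fractions with denominator $w(q)$, and this set has gaps of at most $2/w(q)$.
So $\|s\alpha+\beta\|\le2/w(q)$ with probability $\gg1/w(q)$, and
(\ref{eq:kernel}) applies.

For (\ref{eq:minor}), it suffices in the same way to have
$\|s\alpha+t\beta\|\le2/\ell$ with probability $\gg1/\ell$. If
$\alpha\in\mathfrak M_1$, take $s=1$ and use Dirichlet's theorem to find
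$t\le\ell$ with $\|t\beta\|\le1/\ell$. Otherwise choose $r\le\ell$ with
$\theta=\|r\Pi\alpha\|\le1/\ell$. As $r\Pi\mid M$, we have $\theta>L^{-7}$. Each
class modulo $r\Pi$ has at least $L^8$ members $s\le L^{10}$, and along it
$s\alpha+\beta$ moves round the circle in steps of $\theta$. So a proportion
$\gg1/\ell$ of these points lie within $1/\ell$ of $0$.

\emph{Step 2: the test.} Let $\mathcal K$ be the set of products
$\prod_{p\le\ell}p^{a_p}$ with $0\le a_p<4\ell^2$. By Chebyshev's bound,
$|\mathcal K|=L^{O(1)}$. Let $\mathcal T$ be the set of pairs $\tau=(k,X)$, where
$k\in\mathcal K$ and $X$ is a power of $2$ with $L^{11}\le X/k<L^{15}$. Choose
$\tau\in\mathcal T$ uniformly and $(s,t,h)$ as above. Take a random
$(s,t,h)$-line in the box $[1,\lfloor X/k\rfloor]\times[1,L^2]$, and apply
$(u,v)\mapsto(ku,v)$. This defines a test of size $L^{O(1)}$ on the union of the
stretched boxes.

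Put $A=\prod_{\ell<p\le D}p$ and $B=\Pi^{4\ell^2}$. The form $Au+Bv$ takes the
value $k(As+tB/k)$ on the direction $(ks,t)$. Each prime up to $D$ divides
exactly one of $As$ and $tB/k$, so the $D$-smooth part of this value is $k$.
Hence the form is admissible. Let $G$ be given by Proposition~\ref{prop:enc}, and
let $\nu_\tau$ be the spectral measure of $G_\tau(u,v)=G(ku,v)$ on its box. By
(\ref{eq:parseval}),
\begin{equation}\label{eq:total}
\sum_{\tau\in\mathcal T}\int W\,d\nu_\tau\ll C^2|\mathcal T| .
\end{equation}

\emph{Step 3: comparing dilations.} Put
$\mu_\tau(q)=\nu_\tau(\alpha\in\mathfrak M_q)$. Call $\tau=(k,X)$ \emph{interior}
if $\Pi^\ell\mid k$ and $X/k<L^{14}$. At least half of all pairs are interior.
Let $\tau$ be interior, $1<q\mid M$, $p=p(q)$ and $0\le a<\ell/p$. Then
$\tau/p^a:=(k/p^a,X)$ lies in $\mathcal T$, and
$G_\tau(u,v)=G_{\tau/p^a}(p^au,v)$. Therefore
\[
\hat G_\tau(\gamma,\beta)=p^{-a}\sum_{p^a\alpha=\gamma}
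\hat G_{\tau/p^a}(\alpha,\beta).
\]
If $\gamma\in\mathfrak M_q$, then all these $\alpha$ lie in $\mathfrak M_{qp^a}$,
because $p\mid q$. Apply Cauchy--Schwarz and integrate. The two boxes differ in
size by a factor of at most $2p^a$, so
\[
w(q)\,\mu_\tau(q)\le2\,w(qp^a)\,\mu_{\tau/p^a}(qp^a).
\]
Divide by $w(q)$ and average over $a$, which takes at least $\ell/p$ values. Then
sum over $q$ and over interior $\tau$. For a given $q'\in\mathcal Q$, the numbers
$p/w(q)$ over all representations $q'=qp^a$ add up to at most $2$. Hence, by
(\ref{eq:major}) and (\ref{eq:total}),
\[
\sum_{\tau\ \mathrm{interior}}\ \sum_{1<q\mid M}\mu_\tau(q)
\le\frac4\ell\sum_{\tau\in\mathcal T}\sum_{q'\in\mathcal Q}w(q')\mu_\tau(q')
\ll\frac{C^2|\mathcal T|}\ell .
\]
By (\ref{eq:minor}) and (\ref{eq:total}), the remaining mass of the measures
$\nu_\tau$ obeys the same bound. Each of them has total mass $1$, so
$|\mathcal T|/2\ll C^2|\mathcal T|/\ell$, that is, $C^2\gg\ell$.\qed
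\end{proof}

By Proposition~\ref{prop:examples}, the bound $c\sqrt{\log L}$ is sharp up to the
value of $c$. Choosing $L$ as before, we obtain a quantitative form of Tao's
theorem for vectors.
\begin{corollary}
For large $N$, every sequence of $N$ unit vectors in a Hilbert space has
discrepancy $\gg(\log\log N/\log\log\log N)^{1/2}$.
\end{corollary}

\section{Discussion}
The least possible $L$-discrepancy of an infinite sequence is now known to be
$(\log L)^{1+o(1)}$ for signs, and of order $\sqrt{\log L}$ for unit vectors.
Sections~\ref{sec:enc} and~\ref{sec:vec} on their own also form a short proof of
the Erd\H{o}s discrepancy conjecture. Our results are asymptotic, and they do not
give exact thresholds such as the one in~\cite{KL}.

In terms of the length $N$ a gap remains. The least discrepancy of a $\pm1$
sequence lies between $(\log\log N)^{1-o(1)}$ and $O(\log N)$, and we have
neither proved nor disproved Erd\H{o}s's conjecture that the upper bound is the
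truth. The loss occurs in locating the segment. Proposition~\ref{prop:enc}
imposes more than $L$ congruences to coprime moduli, which makes $N$ at least
exponential in $L$. A better Kakeya set would therefore not take
Corollary~\ref{cor:signs} beyond order $\log\log N$. To go further one would need
to find suitable configurations of progressions among much smaller integers.

\appendix
\section{Two Lemmas Used in Proposition~\ref{prop:periodic}}\label{sec:app}
The first lemma is a weak form of a theorem of Loxton~\cite{Loxton}, and rests on
identities of Cassels~\cite{Cassels}. Norms of a cyclotomic integer refer to the
list of its conjugates.

\begin{lemma}\label{lem:cyc}
For $0<\eps<1$ and $Z\in\Z[e(1/q)]$,
\[
\|Z\|_\infty\le(q/\varphi(q))^{O_\eps(1)}\,\|Z\|_2^{2+2\eps}.
\]
\end{lemma}
\begin{proof}
Constants here may depend on $\eps$. We use induction on $q$, the cases $q=1$ and
$Z=0$ being clear. Let $p\mid q$. If $p^2\mid q$, write
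$Z=\sum_{a=0}^{p-1}Z_ae(a/q)$ with $Z_a\in\Z[e(p/q)]$. Averaging over conjugates
gives $\|Z\|_2^2=\sum\|Z_a\|_2^2$. So the bound for $q/p$ passes to $q$ with the
same constant.

If $p\,\|\,q$, write $Z=\sum_{a=0}^{p-1}Z_ae(a/p)$ with $Z_a\in\Z[e(p/q)]$. Let
$Z'$ be the mean of the $Z_a$, and put $w_a=\|Z_a-Z'\|_2^2/\|Z\|_2^2$. Averaging
over conjugates now gives $\sum w_a=1-1/p$. Choose $a_0$ with $w_{a_0}$ least,
and put
\[
\theta=p\,w_{a_0}\le1,\qquad m_a=\|Z_a-Z_{a_0}\|_2^2/\|Z\|_2^2 .
\]
Then $\sum m_a=\sum w_a+\theta\le1+\theta$. Since $Z=\sum(Z_a-Z_{a_0})e(a/p)$, it
suffices to show that $\sum m_a^{1+\eps}\le1+O(1/p)$.

Call $a$ \emph{large} if $m_a^\eps>1/8$, and let $B$ be the sum of $m_a$ over
large $a$. There are $O(1)$ large indices and every $w_a$ is at least $\theta/p$.
So the sum of $w_a$ over large $a$ is at most $1-\theta+O(1/p)$. By Minkowski's
inequality,
\[
B\le1-\theta+O\big(1/p+\sqrt{\theta/p}\,\big)\le1-\theta/2+O(1/p).
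\]
Therefore
\[
\sum_am_a^{1+\eps}\le B^{1+\eps}+\frac{1+\theta-B}8
\le\frac{7B+1+\theta}8+O(1/p)\le1+O(1/p),
\]
as required.\qed
\end{proof}

The second lemma is a Riesz product estimate in the manner of
M\'ela~\cite{Mela}.

\begin{lemma}\label{lem:riesz}
Let $K\ge1$, let $P:\Z/m\Z\to[-K,K]$, and put $W=\sum_\gamma|\hat P(\gamma)|$.
Let $\gamma_1,\dots,\gamma_t\in\frac1m\Z/\Z$ be such that the sums
$\sum\epsilon_j\gamma_j$ with $\epsilon_j\in\{0,\pm1\}$ are distinct. Then
$\sum_j|\hat P(\gamma_j)|\ll K\log(2+W)$.
\end{lemma}
\begin{proof}
With $\theta_j=\arg\hat P(\gamma_j)$, consider the polynomial
\[
\Psi(\rho)=\E_h\,P(h)\prod_{j=1}^t\big(1+\rho\cos(2\pi\gamma_jh+\theta_j)\big).
\]
For $-1\le\rho\le1$ the product is nonnegative and has mean $1$, so
$|\Psi(\rho)|\le K$. The coefficient of $\rho$ is $\sum_j|\hat P(\gamma_j)|$.
Since the sums are distinct, the coefficient of $\rho^r$ has modulus at most
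$2^{-r}W$. So the truncation of $\Psi$ at degree $d=\lceil\log_2(2+W)\rceil$ is
bounded by $2K$ on $[-1,1]$. By Bernstein's inequality, its derivative at $0$ is
at most $2Kd$.\qed
\end{proof}
\end{document}
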